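\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\def\ZZ{\mathbf{Z}}
\def\Zl{\overline{\mathbf{Z}}_\ell}
\def\Ql{\overline{\mathbf{Q}}_\ell}
\def\Fl{\overline{\mathbf{F}}_\ell}
\def\GL{\mathrm{GL}}
\def\End{\mathrm{End}}
\def\ind{\mathrm{ind}}
\def\Rr{\mathscr{R}}
\def\Hh{\mathscr{H}}
\def\Ss{\mathscr{S}}
\def\Bb{\mathscr{B}}
\def\Mm{\mathscr{M}}
\def\kk{\mathfrak{k}}
\def\bs{\mathbf{s}}
\def\x{\mathsf{x}}
\def\y{\mathsf{y}}
\def\eps{\varepsilon}
\def\TT{\boldsymbol{\Theta}}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\title[Structure of the $\ell$-blocks of $\GL_m(D)$]
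{Structure and classification of the $\ell$-blocks of $\GL_n(F)$ and its inner forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G=\GL_m(D)$ be an inner form of a general linear group over a nonarchimedean local field of residue characteristic $p$, and let $\ell\neq p$ be a prime. We describe every block of smooth representations of $G$, over $\Zl$ or over an algebraically closed field of characteristic $\ell$, as the module category of an explicit algebra. This algebra is obtained from a lattice, defined by symmetric polynomials, in a sum of tensor products of affine $q$-Schur algebras. For odd $\ell$ we then classify up to equivalence the blocks over $\Zl$ attached to a single inertial class of supercuspidal representations. Unlike their complex counterparts, they depend on the Hasse invariant of $D$.
\end{abstract}

\maketitle

\section*{Introduction}

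Once a category of representations has been decomposed into blocks, two questions remain: what each block is, and when two blocks are equivalent. Let $F$ be a nonarchimedean locally compact field of residue characteristic $p$, let $D$ be a central division $F$-algebra, and put $G=\GL_m(D)$. For complex representations of $G$, each Bernstein block is the module category of a tensor product of affine Hecke algebras of type A \cite{SS6}.

Now let $R$ be an algebraically closed field of characteristic $\ell\neq p$. S\'echerre and Stevens \cite{SS}, following Vign\'eras \cite{V98} in the split case, proved that the category of smooth $R$-representations of $G$ has a block decomposition
\[
\Rr_R(G)=\prod_\Omega\Rr_R(\Omega)
\]
indexed by the inertial classes of supercuspidal pairs. The decomposition lifts to $\Zl$, by Helm \cite{H16} in the split case and by Helm, Kurinczuk, Skodlerack and Stevens \cite{HKSS} in general. The Hecke algebra of a type no longer describes $\Rr_R(\Omega)$, and S\'echerre and Stevens ask for an algebra which does. Chinello \cite{C} reduced their question to level zero, where he left it open.

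We answer it by means of $\Zl$-algebras $\Bb(m,Q,t)$, depending on an integer $m\geqslant1$ and two powers $Q,t$ of $p$, whose definition involves no $p$-adic group and no finite group of Lie type. The affine $q$-Schur algebra has a basis indexed by periodic matrices of nonnegative integers. We replace each entry by a multiset of $\ell$-power roots of unity stable under $\zeta\mapsto\zeta^Q$, and we require that a shift by one period raise the entries to the power $t$. Over $\Ql$, these matrices are multiplied by the usual rule, separately for each orbit of roots of unity. Then $\Bb(m,Q,t)$ consists of the linear combinations whose coefficients are symmetric polynomials in the entries (Definition~\ref{def}).

\begin{thmA}
Let $R$ be a commutative $\Zl$-algebra. Then $\Rr_R(G)$ is a product of subcategories $\Rr_R(\Omega)$, indexed by the inertial supercuspidal classes of $G$ over $\Fl$, with the following description. If $\Omega$ is the class of $\rho_1^{\otimes m_1}\otimes\dots\otimes\rho_h^{\otimes m_h}$, with the $\rho_i$ pairwise inertially inequivalent, then $\Rr_R(\Omega)$ is equivalent to the category of modules over
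\[
R\otimes_{\Zl}\Bb(m_1,Q_1,t_1)\otimes_{\Zl}\dots\otimes_{\Zl}\Bb(m_h,Q_h,t_h),
\]
where $Q_i,t_i$ are read off from the type of $\rho_i$. If $R$ is $\Zl$ or an algebraically closed field of characteristic $\ell$, these subcategories are the blocks.
\end{thmA}

The parameters are given in Section~\ref{S5}. For the principal block, $h=1$, the residue field of $D$ has $Q$ elements, and a uniformizer of $D$ acts on it by $u\mapsto u^t$. Thus $t$ records the Hasse invariant.

Call a block \emph{simple} if $h=1$. Write $e$ for the order of $Q$ modulo $\ell$ and $a$ for the $\ell$-adic valuation of $Q^e-1$. Our second result is a complete classification of the simple blocks over $\Zl$, for odd $\ell$. The residue characteristics of the two blocks compared may differ.

\begin{thmB}
Let $\ell$ be odd. The $\Zl$-algebras $\Bb(m,Q,t)$ and $\Bb(m',Q',t')$ are Morita equivalent if and only if:
\begin{enumerate}
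\item $m=m'$;
\item $Q=Q'$, in case $m\geqslant3$;
\item either $e>m$ and $e'>m$, or else $e=e'\leqslant m$, $a=a'$ and $t'^{\,e}\equiv t^{\pm e}\bmod\ell^a$.
\end{enumerate}
\end{thmB}

The class of $t^{\pm e}$ modulo $\ell$ is already an invariant over $\Fl$, when $e\leqslant m$ (Proposition~\ref{modl}). So inner forms have blocks which are not equivalent to any simple block of a split group, and inner forms with the same $m$ and the same degree can have inequivalent principal blocks. Neither phenomenon occurs over the complex numbers. We do not classify the blocks for $\ell=2$, and over $\Fl$ we obtain only necessary conditions. For blocks which are not simple, the factor-by-factor extension of Theorem~B is false (Remark~\ref{cancel}).

Several earlier results describe part of this structure. For the unipotent block of $\GL_n(F)$, Vign\'eras \cite{V03}, inspired by Takeuchi \cite{T}, showed that an affine $q$-Schur algebra describes the quotient by a nilpotent ideal. We use her progenerator, and recover her algebra as a quotient of ours. Miemietz and Stroppel \cite{MiS} studied that quotient through merge and split operators, which also appear below. Berry \cite{B} described the derived category of the same block by a differential graded endomorphism algebra. Dat \cite{D18} reduced the level zero blocks of $\GL_n(F)$ to unipotent ones, and Dat and Fintzen \cite{DF} reduce blocks of tame groups to level zero. Supercuspidal blocks were treated by Dat \cite{D12} and by Drevon and S\'echerre \cite{DS}. An essential input for us is the computation of the endomorphism ring of the Gelfand--Graev representation of a finite general linear group, due to Helm \cite{H20}, in work with Moss, and reproved by Li and Shotton \cite{LS}.

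Here is the plan of the proof. The algebras are defined in Section~\ref{S1}. In Section~\ref{S2} we decompose the endomorphism algebra of the progenerator into double cosets, each of which contributes a free module of rank one over a ring of symmetric functions. In Section~\ref{S3} we compute the multiplication over $\Ql$. The main point, in Section~\ref{S4}, is that the standard basis over $\Ql$ yields generators of these integral modules. Section~\ref{S5} deduces Theorem~A. For Theorem~B we study, in Section~\ref{S6}, the kernel $I$ of the map onto Vign\'eras's algebra. A central unit of the quotient acts on $I/I^2$ by conjugation, and in Section~\ref{S7} we recover $t$ from this action.

\section*{Notation}

We fix distinct primes $p$ and $\ell$. Representations are smooth, equivalences are linear over the coefficient ring, and a subscript $\Ql$ or $\Fl$ denotes extension of scalars. Throughout, $Q>1$ is a power of $p$ and $t\in p^\ZZ$. A \emph{composition} is a finite sequence of nonnegative integers. We write $[n]_v!$ and $\binom{n}{i}_v$ for the Gaussian factorials and binomial coefficients, which are polynomials in $v$.

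\section{Coloured Schur algebras}\label{S1}

\subsection{}\label{affine}
We first recall the affine $q$-Schur algebras \cite{G99,L}. For $r\geqslant1$, let $W_r$ be the group of bijections $w$ of $\ZZ$ such that $w(i+r)=w(i)+r$, and let $W_0$ be trivial. The group $W_r$ is generated by the rotation $\pi:i\mapsto i+1$ and the periodic transpositions $\sigma_i$ of $i$ and $i+1$, for $1\leqslant i<r$. Its Hecke algebra $H_r(v)$ has a basis $(T_w)$, with $T_wT_{w'}=T_{ww'}$ when lengths add, and $(T_{\sigma_i}-v)(T_{\sigma_i}+1)=0$.

A composition $\lambda$ of $r$ with $n$ parts, extended periodically, cuts $\ZZ$ into consecutive intervals $\lambda[i]$, with $\lambda[1]\cup\dots\cup\lambda[n]=\{1,\dots,r\}$. Let $W_\lambda$ be the subgroup preserving each interval, and put
\[
\Sigma_\lambda=\sum_{w\in W_\lambda}T_w,\qquad P_\lambda=\prod_{i=1}^n[\lambda_i]_v!.
\]
Let $\Mm(n,r)$ be the set of matrices $M=(m_{ij})_{i,j\in\ZZ}$ of nonnegative integers such that $m_{i+n,j+n}=m_{ij}$ and the entries of rows $1,\dots,n$ add up to $r$. If $M$ has row sums $\lambda$ and column sums $\mu$, the elements $w$ with $|\lambda[i]\cap w(\mu[j])|=m_{ij}$ form a $(W_\lambda,W_\mu)$-double coset, and each double coset arises once. Let $T_M$ be the sum of the $T_w$ over this double coset, and $d_M$ its shortest element.

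Reading the entries of $M$ row by row gives a refinement $\alpha$ of $\lambda$, and reading them column by column gives a refinement $\beta$ of $\mu$. The element $d_M$ is a \emph{block permutation} from $\beta$ to $\alpha$: it maps each interval of $\beta$ increasingly onto an interval of $\alpha$. We have
\begin{equation}\label{double}
\Sigma_\lambda T_{d_M}\Sigma_\mu=P_\alpha T_M.
\end{equation}
If $M'$ has row sums $\mu$, there are polynomials $g_{MM'}^{M''}\in\ZZ[v]$ such that
\begin{equation}\label{schur}
T_MT_{M'}=P_\mu\sum_{M''}g_{MM'}^{M''}(v)\,T_{M''}.
\end{equation}
Otherwise put $g_{MM'}^{M''}=0$. These are the structure constants of the affine Schur algebra $S(n,r;v)=\End_{H_r(v)}(\bigoplus_\lambda\Sigma_\lambda H_r(v))$.

Over a field, the centre of $H_r(v)$ is the ring of symmetric Laurent polynomials in $r$ variables, whose product is a scalar multiple of $T_\pi^r$. The algebra $H_r(v)$ is finite and free over its centre, and becomes central simple over the fraction field. For $n\geqslant r$, the algebra $S(n,r;v)$ has the same centre.

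\subsection{}
A \emph{label} is a finite multiset of roots of unity of order prime to $p$ in $\Zl$, stable under $\zeta\mapsto\zeta^Q$. The labels form a commutative monoid $X=\coprod_nX_n$, graded by the cardinality $|s|$. It is free on the set $\Theta$ of orbits of $\zeta\mapsto\zeta^Q$, which we call \emph{colours}. For $\theta\in\Theta$, put $v_\theta=Q^{-|\theta|}$. Let $\tau$ be the automorphism of $X$ induced by $\zeta\mapsto\zeta^t$, let $b(\theta)$ be the length of the $\tau$-orbit of $\theta$, and let $\Theta_0$ be a set of representatives of these orbits.

Let $A_n$ be the algebra of functions $X_n\to\Zl$ given by symmetric Laurent polynomials in $n$ variables with coefficients in $\Zl$. It is free of finite rank and separates the points of $X_n$. For a composition $\alpha$, put $X_\alpha=\prod X_{\alpha_i}$ and $A_\alpha=\bigotimes A_{\alpha_i}$. An element of $A_\alpha$ whose values are units is invertible in $A_\alpha$.

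\begin{lemm}\label{gamma}
For labels $s=\sum n_\theta\theta$ and $s'=\sum n'_\theta\theta$, put $\gamma(s,s')=\prod_\theta Q^{|\theta|n_\theta n'_\theta}$. Then $\gamma$ defines a unit of $A_n\otimes A_{n'}$, for all $n,n'$.
\end{lemm}

\begin{proof}
Evaluate the polynomial $\prod_{i,j}(\xi_i^Q-\xi_j'^Q)/(\xi_i-\xi'_j)$ at $(s,s')$. Raising to the power $Q$ permutes the pairs with $\xi_i\neq\xi'_j$, so together they contribute $1$. Each pair with $\xi_i=\xi'_j$ contributes $Q\xi_i^{Q-1}$, and the product of the $\xi_i^{Q-1}$ over these pairs is $1$ for the same reason.
\end{proof}

\subsection{}\label{labelled}
Fix $N\geqslant m$. A \emph{labelled matrix} is a matrix $\bs=(s_{ij})_{i,j\in\ZZ}$ of labels such that
\[
s_{i+N,j+N}=\tau(s_{ij})
\]
and $M=(|s_{ij}|)$ lies in $\Mm(N,m)$. Given $M$, such a matrix is determined by its rows $1,\dots,N$. Thus these matrices form a set $X_M=X_\alpha$, with $\alpha$ as in \S\ref{affine}, and we put $A_M=A_\alpha$.

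The multiplicities of a colour $\theta$ in the entries of $\bs$ form a matrix $\bs(\theta)\in\Mm(Nb(\theta),r_\theta)$, for some $r_\theta\geqslant0$. We call $(r_\theta)_{\theta\in\Theta_0}$ the \emph{type} of $\bs$; it satisfies $\sum r_\theta|\theta|=m$. The matrices $\bs(\theta)$, for $\theta\in\Theta_0$, determine $\bs$ and are otherwise arbitrary. Hence the $\Ql$-vector space with basis the symbols $[\bs]$, with the product
\begin{equation}\label{product}
[\bs]\,[\bs']=\sum_{\bs''}\ \prod_{\theta\in\Theta_0}g_{\bs(\theta)\bs'(\theta)}^{\bs''(\theta)}(v_\theta)\ [\bs''],
\end{equation}
is the algebra
\begin{equation}\label{generic}
\bigoplus_{(r_\theta)}\ \bigotimes_{\theta\in\Theta_0}S(Nb(\theta),r_\theta;v_\theta).
\end{equation}

\begin{defi}\label{def}
Let $\Ss_N(m,Q,t)$ be the $\Zl$-submodule of \eqref{generic} spanned by the elements
\[
[M,f]=\sum_{\bs\in X_M}f(\bs)\,[\bs],\qquad M\in\Mm(N,m),\quad f\in A_M.
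\]
Define $\Bb_N(m,Q,t)$ in the same way, using only the labels made of roots of unity of $\ell$-power order, and put $\Bb(m,Q,t)=\Bb_m(m,Q,t)$.
\end{defi}

These lattices are subalgebras; this will follow from Theorem~\ref{levelzero}. The constants $g$ are unchanged when all matrix indices are translated, or reversed by $i\mapsto1-i$, since both operations come from automorphisms of the Hecke algebra permuting its basis. Therefore the choice of $\Theta_0$ is irrelevant, and replacing $t$ by $t^{-1}$ gives isomorphic algebras.

\section{Gelfand--Graev idempotents}\label{S2}

\subsection{}
Let $G=\GL_m(D)$, let $\kk$ be the residue field of $D$ and $Q$ its cardinality. Fix a uniformizer $\varpi$ of $D$, acting on $\kk$ by $u\mapsto u^t$. Extend the standard basis of the right vector space $D^m$ by $\mathbf e_{i+m}=\mathbf e_i\varpi^{-1}$, and embed $W_m$ in $G$ by $w\mathbf e_i=\mathbf e_{w(i)}$. Let $\Hh$ be the Hecke algebra of $G$ over $\Zl$, for a Haar measure giving open pro-$p$ subgroups a volume in $p^\ZZ$.

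Let $\alpha$ be a composition of $m$; zero parts play no role in this section. Write $K_\alpha$ for the corresponding standard parahoric subgroup, $K_\alpha^1$ for its pro-$p$ radical, and $L_\alpha=K_\alpha/K_\alpha^1=\prod\GL_{\alpha_i}(\kk)$. We view $\Zl[L_\alpha]$ inside $\Hh$. Fix a nontrivial character $\psi$ of $\kk$ which factors through the trace to the prime field. Let $\eps_\alpha\in\Zl[L_\alpha]$ be the idempotent of the character $u\mapsto\psi(\sum u_{i,i+1})$ of the upper unitriangular subgroup of $L_\alpha$.

We use three known facts about finite general linear groups.

\smallskip\noindent(G1) The generic irreducible $\Ql$-representations $\rho_s$ of $L_\alpha$ are parametrized by $s\in X_\alpha$, through the eigenvalues of semisimple classes. Letting $\eps_\alpha\Zl[L_\alpha]\eps_\alpha$ act on the lines $\eps_\alpha\rho_s$ identifies it with $A_\alpha$ (\cite[Theorem 10.1]{H20}, \cite{LS}). We write $1_s\in A_{\alpha,\Ql}$ for the characteristic function of $s$.

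\smallskip\noindent(G2) The only generic constituent of the parabolically induced representation $\rho_s\times\rho_{s'}$ is $\rho_{s+s'}$. If $\theta$ is a colour, then $\rho_\theta\times\rho_\theta$ has exactly one other constituent, of dimension $v_\theta\dim\rho_{2\theta}$. The automorphism $u\mapsto u^t$ permutes the labels by $\tau^{\pm1}$. All this follows from \cite{G55}.

\smallskip\noindent(G3) Let $U,U'$ be the unipotent radicals of two parabolic subgroups of $L_\alpha$ with a common Levi factor, and let $e_U,e_{U'}$ be their averaging idempotents. Right multiplication by $e_{U'}$ is a bijection from $\Zl[L_\alpha]e_U$ to $\Zl[L_\alpha]e_{U'}$ \cite{HL}.

\smallskip
If $\alpha$ has $r$ parts, $L_\alpha$ acts on the interval $\alpha[i+r]$ through the conjugate by $\varpi$ of its action on $\alpha[i]$. Replacing $t$ by $t^{-1}$ if necessary, as \S\ref{labelled} allows, we may assume that a label $s$ on $\alpha[i]$ corresponds to the label $\tau(s)$ on $\alpha[i+r]$.

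\subsection{}
Suppose that $\alpha$ refines $\lambda$, and put $U=K^1_\alpha/K^1_\lambda$. Let $w_{\lambda\alpha}$ be the permutation matrix which reverses the order of the intervals of $\alpha$ inside each interval of $\lambda$, and is increasing on each of them. Define the \emph{merge} and the \emph{split}
\[
\x_{\lambda\alpha}=\eps_\lambda w_{\lambda\alpha}\eps_\alpha,\qquad
\y_{\alpha\lambda}=|U|\,\eps_\alpha w_{\lambda\alpha}^{-1}\eps_\lambda.
\]
For $s\in X_\alpha$, let $s^+\in X_\lambda$ be obtained by adding the labels in each part of $\lambda$. For $f\in A_\lambda$, define $f^+\in A_\alpha$ by $f^+(s)=f(s^+)$.

\begin{lemm}\label{xy}
\begin{enumerate}
\item If $\beta$ refines $\alpha$, then $\x_{\lambda\alpha}\x_{\alpha\beta}=\x_{\lambda\beta}$ and $\y_{\beta\alpha}\y_{\alpha\lambda}=\y_{\beta\lambda}$.
\item Multiplication by $\x_{\lambda\alpha}$ is a bijection $\eps_\alpha\Zl[L_\alpha]\to\eps_\lambda\Zl[L_\lambda]e_U$, and multiplication by $\y_{\alpha\lambda}$ is a bijection $\Zl[L_\alpha]\eps_\alpha\to e_U\Zl[L_\lambda]\eps_\lambda$.
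\item For $f\in A_\lambda$, we have $f\x_{\lambda\alpha}=\x_{\lambda\alpha}f^+$ and $\y_{\alpha\lambda}f=f^+\y_{\alpha\lambda}$.
\item The part of $\y_{\alpha\lambda}\x_{\lambda\alpha}$ supported in $K_\alpha$ is $\eps_\alpha$.
\end{enumerate}
\end{lemm}

\begin{proof}
We work in $L_\lambda$, with $w=w_{\lambda\alpha}$ and $U^-$ opposite to $U$. We have $\eps_\alpha=\eps^0e_U$ and $w^{-1}\eps_\lambda w=\eps^0e'$, where $\eps^0$ is the Gelfand--Graev idempotent of the Levi subgroup $L_\alpha$ and $e'$ is the idempotent of a character of $U^-$.

In the product $\x_{\lambda\alpha}\x_{\alpha\beta}$, the factor $\eps^0$ is absorbed by $\eps_\lambda w$, while $e_U$ commutes with $w_{\alpha\beta}$ and is absorbed by $\eps_\beta$. The same holds for splits, whence (i). For a permutation $g$, the element $\eps_\lambda ge_U$ vanishes as soon as $gUg^{-1}$ contains a simple root subgroup. This leaves only the open cell $wU^-L_\alpha U$ in the Bruhat decomposition, which gives (ii). Part (iii) follows from (G2). Finally $\y_{\alpha\lambda}\x_{\lambda\alpha}=|U|\eps_\alpha e'\eps_\alpha$ and $U^-$ meets $L_\alpha U$ trivially, which gives (iv).
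\end{proof}

\subsection{}
A block permutation $d$ from $\beta$ to $\alpha$ induces an isomorphism $L_\beta\to L_\alpha$ respecting the Gelfand--Graev characters, since $\psi$ is invariant under $u\mapsto u^t$. It therefore transports labels and functions, with a twist by $\tau$ for each period crossed. Put $E_d=\eps_\alpha d\,\eps_\beta$.

\begin{lemm}\label{Ed}
\begin{enumerate}
\item We have $E_df=d(f)E_d$ for $f\in A_\beta$.
\item We have $E_dE_{d'}=E_{dd'}$ for composable block permutations whose lengths add.
\item If $\alpha,\beta$ refine $\lambda$ and $d\in W_\lambda$, then $\x_{\lambda\alpha}E_d\in\x_{\lambda\beta}A_\beta^\times$.
\end{enumerate}
\end{lemm}

\begin{proof}
Part (i) is transport of structure. For (ii), the middle idempotent is that of a character of the pro-$p$ Iwahori subgroup $\mathcal I$. Since lengths add, $\mathcal I=(\mathcal I\cap d^{-1}\mathcal Id)(\mathcal I\cap d'\mathcal Id'^{-1})$, and the idempotents of these two factors are absorbed on the left and on the right respectively. For (iii), by (G3) and Lemma~\ref{xy}(ii), right multiplication by $E_d$ is a bijection $\x_{\lambda\alpha}A_\alpha\to\x_{\lambda\beta}A_\beta$ between free modules of rank one. It is semilinear by (i), so it preserves generators.
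\end{proof}

For $M\in\Mm(N,m)$ with row sums $\lambda$ and column sums $\mu$, let $\Hh_M$ be the part of $\eps_\lambda\Hh\eps_\mu$ supported in $K_\lambda d_MK_\mu$. By the Bruhat decomposition, $\eps_\lambda\Hh\eps_\mu$ is the direct sum of these $\Hh_M$.

\begin{lemm}\label{mackey}
With $\alpha,\beta$ and $d=d_M$ as in {\rm\S\ref{affine}}, the map $f\mapsto\x_{\lambda\alpha}fE_d\,\y_{\beta\mu}$ is a bijection $A_\alpha\to\Hh_M$.
\end{lemm}

\begin{proof}
Put $U=K_\alpha^1/K_\lambda^1$ and $U'=K^1_\beta/K^1_\mu$. The images of $K_\lambda\cap dK_\mu d^{-1}$ and $K_\lambda\cap dK^1_\mu d^{-1}$ in $L_\lambda$ are $L_\alpha U$ and $U$, and symmetrically in $L_\mu$ (see \cite[\S3]{Mo}). Hence $h\otimes h'\mapsto hdh'$ identifies
\[
\Zl[L_\lambda]e_U\otimes_{\Zl[L_\alpha]}e_{U'}\Zl[L_\mu]
\]
with the module of $(K^1_\lambda,K^1_\mu)$-invariant functions on $K_\lambda dK_\mu$. Multiply by $\eps_\lambda$ and $\eps_\mu$, and apply Lemma~\ref{xy}(ii) and (G1).
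\end{proof}

\section{A computation in characteristic zero}\label{S3}

\subsection{}
A \emph{word} is a sequence $\omega=(\theta_1,\dots,\theta_r)$ of colours with $\sum|\theta_i|=m$, extended to $\ZZ$ by $\theta_{i+r}=\tau\theta_i$. It is a label for the composition $\alpha=(|\theta_i|)$, so it has a type and an idempotent $1_\omega$. If $\alpha$ refines $\lambda$, we say that $\omega$ refines $\lambda$ and the label $\omega^+\in X_\lambda$, and we write $\x_{\lambda\omega}=\x_{\lambda\alpha}1_\omega$ and $\y_{\omega\lambda}=1_\omega\y_{\alpha\lambda}$.

For two words $\omega,\omega'$ of the same type, let $W(\omega',\omega)$ be the set of $w\in W_r$ such that $\theta'_{w(i)}=\theta_i$ for all $i$. For words of different types, let this set be empty. Each such $w$ determines a block permutation $\tilde w\in W_m$. For $\theta\in\Theta_0$, number the positions of $\theta$ in each word increasingly by $\ZZ$, giving the number $1$ to the first positive position. Then $w$ induces an element $w_\theta\in W_{r_\theta}$, and $w\mapsto(w_\theta)$ is a bijection onto $\prod_\theta W_{r_\theta}$.

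\begin{lemm}\label{hecke}
The spaces $1_{\omega'}\Hh_{\Ql}1_\omega$ have bases $(T_w)_{w\in W(\omega',\omega)}$ with the following properties.
\begin{enumerate}
\item $T_w$ is a multiple of $E_{\tilde w}1_\omega$, and equals it if $w$ is a power of $\pi$.
\item If $\sigma_i$ exchanges two letters lying in the same part of $\lambda$, then $\x_{\lambda\omega'}T_{\sigma_i}=c\,\x_{\lambda\omega}$, where $c=v_\theta$ if both letters equal $\theta$, and $c=1$ if they differ.
\item The map $T_w\mapsto\bigotimes_\theta T_{w_\theta}\in\bigotimes_{\theta\in\Theta_0}H_{r_\theta}(v_\theta)$ is compatible with products.
\end{enumerate}
\end{lemm}

\begin{proof}
A colour is not a sum of two nonzero labels. By Lemma~\ref{xy}(iii), $1_\omega$ therefore kills every proper merge out of which it could be composed, and likewise every proper split. So Lemma~\ref{mackey} shows that the $E_{\tilde w}1_\omega$ form a basis.

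Define $T_\pi$ by (i). Define $T_{\sigma_i}$ by (i) and (ii), for the composition $\lambda$ which joins only the two letters; this is possible by Lemma~\ref{Ed}(iii). Then (ii) holds for every $\lambda$, by Lemma~\ref{xy}(i).

The two sides of a braid relation among the $T_{\sigma_i}$ are multiples of the same basis element, by Lemma~\ref{Ed}(ii). They have the same nonzero product with $\x_{(m)\omega'}$, so they are equal. A rotation which cuts no part of $\lambda$ conjugates merges to merges. This gives $T_\pi T_{\sigma_i}=T_{\sigma_{i+1}}T_\pi$ for $i\leqslant r-2$, and $T_\pi^2T_{\sigma_{r-1}}=T_{\sigma_1}T_\pi^2$. All the affine braid relations follow by conjugation. Hence reduced expressions define elements $T_w$, and these satisfy (i) and are nonzero by Lemma~\ref{Ed}(ii).

We now compute $T_{\sigma_i}^2$, with $\lambda$ joining only the two letters. If they differ, the part of $1_\omega\Hh_{\Ql}1_\omega$ supported in $K_\lambda$ is a line, and (ii) gives $T_{\sigma_i}^2=1$. If both equal $\theta$, this part has dimension $2$, and its characters correspond to the two constituents of $\rho_\theta\times\rho_\theta$. On the generic one, $T_{\sigma_i}$ acts by $v_\theta$. It vanishes at the identity of $L_\lambda$, so it has trace zero in the regular representation. By (G2), its other eigenvalue is $-1$.

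It suffices to check (iii) for left multiplication by the generators. A rotation, or a transposition of two different letters, is increasing on the positions of each colour. It sends $T_w$ to a basis element and multiplies each $w_\theta$ by a power of $\pi$. A transposition of two equal letters induces a simple reflection in one factor $W_{r_\theta}$, and it lengthens $w$ if and only if it lengthens $w_\theta$. The quadratic relations then agree.
\end{proof}

\subsection{}
Let $s\in X_\lambda$, with $s_i=\sum n_{i\theta}\theta$, and put $P_s=\prod_{i,\theta}[n_{i\theta}]_{v_\theta}!\neq0$. For words $\omega,\omega'$ refining $s$, let $\Sigma_{\omega'\omega}$ be the sum of the $T_w$ over the $w\in W(\omega',\omega)$ which keep each letter in its part of $\lambda$.

\begin{lemm}\label{symm}
We have $\y_{\omega'\lambda}\x_{\lambda\omega}=\Sigma_{\omega'\omega}$ and $\x_{\lambda\omega}\y_{\omega\lambda}=P_s1_s$.
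\end{lemm}

\begin{proof}
Fix $\omega'$ and let $\omega$ vary. The first product is supported in $K_\lambda$, so it is a combination $\sum c_wT_w$ of the terms of $\Sigma_{\omega'\omega}$. Multiplying on the right by $T_{\sigma_i}$ and using Lemma~\ref{hecke}(ii), we get $c_{w\sigma_i}=c_w$. As $c_1=1$ by Lemma~\ref{xy}(iv), all the coefficients are $1$. The second product is a multiple of $1_s$, and its product with $\x_{\lambda\omega}$ is $\x_{\lambda\omega}\Sigma_{\omega\omega}=P_s\x_{\lambda\omega}$.
\end{proof}

In particular, if $\alpha$ refines $\lambda$ and $s\in X_\alpha$, then
\begin{equation}\label{digon}
\x_{\lambda\alpha}1_s\,\y_{\alpha\lambda}=(P_{s^+}/P_s)\,1_{s^+}.
\end{equation}

Let $d$ be a block permutation from $\beta$ to $\alpha$, and let $s\in X_\alpha$. Choose a word $\omega$ refining $s$. Transporting it by $d^{-1}$ gives a word $\omega'$ refining $\beta$ and an element $\delta\in W(\omega,\omega')$ with $\tilde\delta=d$. Put
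\[
C_d(s)=P_s^{-1}\,\x_{\alpha\omega}T_\delta\,\y_{\omega'\beta}.
\]
For a labelled matrix $\bs\in X_M=X_\alpha$, with the notation of \S\ref{affine}, put
\[
\Phi([\bs])=\x_{\lambda\alpha}\,C_{d_M}(\bs)\,\y_{\beta\mu}.
\]

\begin{prop}\label{char0}
These elements do not depend on the choice of $\omega$. The map $\Phi$ is an isomorphism from the algebra \eqref{generic} to the matrix algebra $\bigoplus_{\lambda,\mu}\eps_\lambda\Hh_{\Ql}\eps_\mu$, where $\lambda,\mu$ run over the compositions of $m$ with $N$ parts.
\end{prop}

\begin{proof}
For each $\lambda$ and each $s\in X_\lambda$, fix a word $\omega(s)$ refining $s$. For $h\in1_s\Hh_{\Ql}1_{s'}$ with $s'\in X_\mu$, put $h^\sharp=\y_{\omega(s)\lambda}\,h\,\x_{\mu\omega(s')}$. By Lemmas~\ref{hecke} and~\ref{symm}, $h\mapsto h^\sharp$ is a bijection onto
\[
\bigotimes_{\theta\in\Theta_0}\Sigma_{\lambda(\theta)}H_{r_\theta}(v_\theta)\Sigma_{\mu(\theta)}
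\]
when $s,s'$ have the same type, and the space is zero otherwise. Here $\lambda(\theta)$ and $\mu(\theta)$ list the multiplicities of $\theta$ in the periodic extensions of $s$ and $s'$. Moreover $h^\sharp h'^\sharp=P_{s'}(hh')^\sharp$.

Let $\bs$ have row sums $s$ and column sums $s'$. Then $\delta_\theta=d_{\bs(\theta)}$ for each $\theta$, so \eqref{double} gives
\[
\Phi([\bs])^\sharp=P_{\bs}^{-1}\,\Sigma_{\omega(s)\omega}\,T_\delta\,\Sigma_{\omega'\omega(s')}=\bigotimes_{\theta\in\Theta_0}T_{\bs(\theta)}.
\]
These elements are independent of $\omega$ and form a basis. The same computation with $\lambda=\alpha$ and $\mu=\beta$ shows that $C_d(s)$ is independent of $\omega$. Finally, comparing \eqref{schur} with \eqref{product} shows that $\Phi$ is multiplicative.
\end{proof}

\section{The integral structure}\label{S4}

Put $C_d=\sum_{s\in X_\alpha}C_d(s)$, so that $\Phi([M,f])=\x_{\lambda\alpha}fC_{d_M}\y_{\beta\mu}$.

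\begin{prop}\label{unit}
For every block permutation $d$ from $\beta$ to $\alpha$, we have $C_d\in A_\alpha^\times E_d$.
\end{prop}

\begin{proof}
The element $C_d$ is supported in $K_\alpha dK_\beta$. By Lemma~\ref{mackey}, it equals $u_dE_d$ for some function $u_d:X_\alpha\to\Ql$.

We first show that $C_dC_{d'}=C_{dd'}$ when lengths add. In $C_d(s)C_{d'}(d^{-1}s)$, the two middle factors multiply to $\Sigma_{\omega'\omega'}$. Since $\delta$ is increasing on each part, $T_\delta\Sigma_{\omega'\omega'}=\Sigma_{\omega\omega}T_\delta$. The claim then follows from $\x_{\alpha\omega}\Sigma_{\omega\omega}=P_s\x_{\alpha\omega}$ and $T_\delta T_{\delta'}=T_{\delta\delta'}$. By Lemma~\ref{Ed}, we get $u_{dd'}=u_d\cdot d(u_{d'})$. So we may assume that $d$ is a rotation, or that it exchanges two adjacent parts within $\{1,\dots,m\}$.

If $d$ is a rotation, then $T_\delta\y_{\omega'\beta}=\y_{\omega\alpha}E_d$, and $u_d=1$ by Lemma~\ref{symm}.

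In the second case, let $\lambda$ be obtained by joining the two parts, and let $s_1,s_2$ be their labels. Each letter of $s_1$ crosses each letter of $s_2$ once, so Lemma~\ref{hecke}(ii) gives
\[
\x_{\lambda\omega}T_\delta=\gamma(s_1,s_2)^{-1}\x_{\lambda\omega'}.
\]
Using Lemma~\ref{symm} and summing over $s$, we get $\x_{\lambda\alpha}C_d=\x_{\lambda\beta}\gamma^{-1}$. On the other hand, Lemma~\ref{Ed} gives a unit $u\in A_\beta^\times$ with
\[
\x_{\lambda\alpha}C_d=\x_{\lambda\alpha}E_d\,d^{-1}(u_d)=\x_{\lambda\beta}\,u\,d^{-1}(u_d).
\]
Hence $d^{-1}(u_d)=(u\gamma)^{-1}$, which is a unit of $A_\beta$ by Lemma~\ref{gamma}.
\end{proof}

\begin{theo}\label{levelzero}
The map $\Phi$ restricts to an isomorphism $\Ss_N(m,Q,t)\to\bigoplus_{\lambda,\mu}\eps_\lambda\Hh\eps_\mu$. For every commutative $\Zl$-algebra $R$, the functor $V\mapsto\bigoplus_\lambda\eps_\lambda V$ is an equivalence from the level zero subcategory of $\Rr_R(G)$ to the category of modules over $R\otimes\Ss_N(m,Q,t)$.
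\end{theo}

\begin{proof}
By Proposition~\ref{unit} and Lemma~\ref{mackey}, $\Phi$ maps $[M,A_M]$ onto $\Hh_M$. This proves the first assertion.

Put $K^1=K^1_{(m)}$. The level zero subcategory is a direct factor with progenerator $\ind_{K^1}^G(R)$ \cite[Appendix A]{D09}. It remains to see that the $\eps_\lambda$ generate $\Zl[\GL_m(\kk)]$ as a two-sided ideal. A simple module over this ring is an $\Fl$-representation. Some Jacquet module of it is nonzero and cuspidal, hence generic \cite[III.1]{V96}. So some $\eps_\lambda$ does not kill it, and this $\lambda$ occurs among our compositions because $N\geqslant m$.
\end{proof}

Every pair $(Q,t)$ arises from a division algebra, namely the field of Laurent series in $\varpi$ over $\mathbf F_Q$ twisted by $u\mapsto u^t$. Thus $\Ss_N(m,Q,t)$ is always an algebra, and its Morita class does not depend on $N\geqslant m$.

\section{Blocks of the category}\label{S5}

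\subsection{}
Call a colour \emph{regular} if its elements have order prime to $\ell$. For a regular colour $\theta$, choose $\zeta_\theta\in\theta$ and $j\in\ZZ$ such that $t_\theta=t^{b(\theta)}Q^{-j}$ fixes $\zeta_\theta$.

\begin{prop}\label{factors}
There is an isomorphism
\[
\Ss_N(m,Q,t)\simeq\prod_{(m_\theta)}\ \bigotimes_\theta\Bb_{Nb(\theta)}(m_\theta,Q^{|\theta|},t_\theta),
\]
where $\theta$ runs over the regular colours modulo $\tau$, and $(m_\theta)$ over the families of nonnegative integers with $\sum m_\theta|\theta|=m$. Over $\Fl$, the factors are the level zero blocks of $G$. The factor $(m_\theta)$ is the block whose supercuspidal support contains $m_\theta$ times the inertial class attached to $\theta$.
\end{prop}

\begin{proof}
Write each root of unity as the product of its $\ell$-regular part and an element of $\ell$-power order. For $\theta$ regular, let $X^\theta$ be the monoid of labels all of whose $\ell$-regular parts lie in $\theta$. Then $X=\bigoplus_\theta X^\theta$. The map $s\mapsto\{\zeta\text{ of $\ell$-power order}:\zeta_\theta\zeta\in s\}$, taken with multiplicities, identifies $X^\theta$ with the monoid of $\ell$-power labels for $Q^{|\theta|}$. It divides cardinalities by $|\theta|$, so it preserves the parameters $v$ of the colours, and it turns $\tau^{b(\theta)}$ into $\zeta\mapsto\zeta^{t_\theta}$. By \eqref{generic}, this gives the isomorphism over $\Ql$.

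We compare the lattices. The algebra $A_n$ is finite over the henselian ring $\Zl$, so it is a product of local rings, one for each possible $\ell$-regular part $s^0$ of a label. Over such a local ring, Hensel's lemma factors the polynomial $\prod_{\xi\in s}(Y-\xi)$ according to the residues of its roots. The local ring is thus generated by the symmetric functions of the roots with a given $\ell$-regular part. The roots above $\zeta_\theta^{Q^i}$ are the $Q^i$th powers of those above $\zeta_\theta$, so the latter suffice. Hence the local ring is the tensor product, over the colours $\theta$ of $s^0$, of the rings of symmetric functions on $\ell$-power labels for $Q^{|\theta|}$. Applying this to each entry of a matrix identifies the lattices.

Let $V$ be a simple $\Fl$-module of the factor $(m_\theta)$. Some character of some $A_\lambda$ occurs in $V$, given by a regular label $s$ of type $(m_\theta)$. So $V^{K^1}$ has a constituent whose supercuspidal support consists of the reductions of the $\rho_\theta$, for the colours $\theta$ of $s$ \cite{J}. By \cite[\S\S8--10]{SS}, the block of $V$ is classified by this support, up to the action of the Galois group of $\kk$ over the residue field of $F$ on each factor. That group acts through $\tau$, so the block is classified by $(m_\theta)$.
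\end{proof}

In particular $\Bb_N(m,Q,t)$ is an algebra, and it describes the principal block of $G$ for any $N\geqslant m$.

\subsection{}
To pass to positive level we use results of Chinello \cite[\S\S3--5]{C}, valid over any algebraically closed field of characteristic different from $p$. Let $\TT$ be one of the formal sums of endo-classes of \cite{SS}. Attached to it are an open pro-$p$ subgroup $J^1$ of $G$, an irreducible representation $\eta$ of $J^1$, and a subgroup $G'\simeq\prod_j\GL_{n_j}(D_j)$. Let $K'$ be the standard maximal compact subgroup of $G'$, let $K'^1$ be its pro-$p$ radical, and let $f_g$ be the characteristic function of $K'^1gK'^1$.

\smallskip\noindent(C1) The representation $\ind_{J^1}^G(\eta)$ is a progenerator of the product of the blocks with invariant $\TT$.

\smallskip\noindent(C2) There is an isomorphism of Hecke algebras $\Hh(G',K'^1)\to\Hh(G,\eta)$, sending $f_g$ to a generator of the one-dimensional space of functions supported on $J^1gJ^1$.

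\smallskip
The isomorphism depends on a choice of extension $\kappa$ of $\eta$. The resulting equivalence matches the block of a supertype $\kappa\otimes\sigma$ with the level zero block of $G'$ given by $\sigma$. Since $J^1$ is a pro-$p$ group, the $\Ql$-representation $\eta$ has a $\Zl$-form whose reduction is the corresponding $\Fl$-representation, and we may choose $\kappa$ compatibly with reduction \cite[\S2]{MS}.

\begin{prop}\label{reduction}
The $\Zl$-representations $\ind_{J^1}^G(\eta)$ are progenerators of direct factors whose product is $\Rr_{\Zl}(G)$, and {\rm(C2)} holds over $\Zl$.
\end{prop}

\begin{proof}
These representations are finitely generated and projective. For different $\TT$ there are no nonzero maps between them, since this is so over $\Ql$. A simple $\Zl$-representation is defined over $\Ql$ or $\Fl$, so it is a quotient of one of them by (C1). This proves the first assertion, which is also contained in \cite{HKSS}.

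The Hecke algebra of $\eta$ commutes with extension of scalars, and over $\Zl$ each double coset $J^1gJ^1$ contributes a free module of rank one. Over $\Ql$, the image of $f_g$ is a multiple of a generator of this module; let $\nu(g)\in\mathbf Q$ be the valuation of the multiplier. Suppose that the coefficient of $f_{gg'}$ in $f_gf_{g'}$ is a power of $p$. By (C2) over $\Fl$, the corresponding structure constant of the integral generators is a unit. Therefore $\nu(gg')=\nu(g)+\nu(g')$.

This applies when $g$ or $g'$ lies in $K'$, so $\nu$ is zero on $K'$ and bi-invariant under it. It applies when $g,g'$ are dominant diagonal matrices of powers of uniformizers, for then $f_gf_{g'}=f_{gg'}$. Finally, in one factor of $G'$, let $g_i$ be the diagonal matrix with $i$ uniformizers followed by ones, and let $g'=g_i^{-1}g_{i+1}$. The coefficient of $f_{g_{i+1}}$ in $f_{g_i}f_{g'}$ is the order of the intersection of the images of $g_i^{-1}K'^1g_i$ and $g'K'^1g'^{-1}$ in $K'/K'^1$. Both are $p$-groups, so $\nu(g_{i+1})=\nu(g_i)+\nu(g_1)$.

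By the Cartan decomposition, $\nu$ is thus the valuation of an unramified character $\chi$ of $G'$. Composing the isomorphism over $\Ql$ with the automorphism $f_g\mapsto\chi(g)^{-1}f_g$, we obtain an isomorphism over $\Zl$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Extend scalars to $R$ in Proposition~\ref{reduction}, and apply Theorem~\ref{levelzero} and Proposition~\ref{factors} to each factor $\GL_{n_j}(D_j)$ of $G'$. The type of $\rho_i$ determines one of these factors, with parameters $(Q,t)$, and a regular colour $\theta$ for it. We get the stated equivalence with $Q_i=Q^{|\theta|}$ and $t_i=t_\theta$.

Each $\Bb(m_i,Q_i,t_i)_{\Fl}$ describes a block, so its centre has connected spectrum. As $\Fl$ is algebraically closed, connectedness is preserved by tensor products and field extensions. Over $\Zl$ the algebra is a free module, so an idempotent with zero reduction is zero. The last assertion follows.
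\end{proof}

\section{The conormal bimodule}\label{S6}

From now on $\Bb=\Bb(m,Q,t)$, and all labels consist of roots of unity of $\ell$-power order. We keep the notation $X_n$ and $A_n$, so that $A_n$ is now local. Multiplying $t$ by a power of $Q$, we may assume that it is an integer.

\subsection{}
Let $J_\alpha\subset A_\alpha$ be the ideal of functions vanishing at the label whose entries are all $1$, and put $I=\bigoplus_M[M,J_M]$. This is the kernel of the projection of $\Bb$ onto the summand of \eqref{generic} involving only the colour $\{1\}$. Thus
\[
\Bb/I=S(m,m;Q^{-1})\quad\text{over }\Zl.
\]
By the formula for $\Phi([M,f])$, the ideal $I$ is generated by the $J_\lambda$.

\begin{lemm}\label{radical}
The Jacobson radical of $\Bb_{\Fl}$ is $I_{\Fl}$.
\end{lemm}

\begin{proof}
By \cite{SS}, a simple object of the principal block is a subquotient of a representation induced from an unramified character of the minimal Levi subgroup. This representation lifts to $\Zl$. The $K^1$-invariants of the lift are induced from the trivial character of a Borel subgroup, so only the colour $\{1\}$ occurs in it, and $I$ kills it. Hence $I_{\Fl}$ lies in the radical.

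By \S\ref{affine}, the quotient is finite and torsion-free over its centre, and generically central simple. So every nonzero ideal of it meets the centre nontrivially. The centre is a finitely generated domain, hence the radical of the quotient is zero.
\end{proof}

The elements $\pi^{\pm m}$ of $G$ normalize each $K_\lambda$ and commute with each $\eps_\lambda$. One of them gives a unit $z\in\Bb$ such that $zfz^{-1}=f\circ\tau$ for $f\in A_\lambda$. Its image in $\Bb/I$ is central. By \S\ref{affine}, over $\Ql$ or $\Fl$, it generates the group of central units of $\Bb/I$ modulo scalars. Conjugation by $z$ defines a bimodule automorphism $\vartheta$ of $I/I^2$.

\subsection{}
We need a polynomial formula for \eqref{digon}. Let $0<i<n$, and let $\x,\y$ be the merge and split between $(i,n-i)$ and $(n)$.

\begin{lemm}\label{shuffle}
Let $f$ be a polynomial symmetric in its first $i$ and in its last $n-i$ variables. Then $\x f\gamma\y\in A_n$ is given by the symmetric polynomial
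\[
\sum_{\substack{B\subset\{1,\dots,n\}\\|B|=i}}f(\xi_B,\xi_{B^c})\prod_{j\in B,\ k\notin B}\frac{\xi_j^Q-\xi_k}{\xi_j-\xi_k}.
\]
\end{lemm}

\begin{proof}
By \eqref{digon}, the value of $\x f\gamma\y$ at $s=\sum n_\theta\theta$ is
\[
\sum_{s'+s''=s}f(s',s'')\prod_\theta\binom{n_\theta}{n'_\theta}_{Q^{|\theta|}}.
\]
We evaluate the polynomial at $s=\{\zeta_j\}$ by putting $\xi_j=\zeta_j(1+\epsilon u_j)$ and letting $\epsilon$ tend to $0$. Let $c_\zeta$ be the number of $j\in B$ with $\zeta_j=\zeta$. The term $B$ vanishes to order at least
\[
\sum_\zeta c_\zeta^2-\sum_\zeta c_\zeta c_{\zeta^Q}=\tfrac12\sum_\zeta(c_\zeta-c_{\zeta^Q})^2.
\]
So it contributes only if $s'=\{\zeta_j\}_{j\in B}$ is a label. In that case the factors which do not tend to zero cancel, and so do the roots of unity in the remaining factors.

What remains is $f(s',s'')$ times a product over the colours. For a colour $\{\zeta,\zeta^Q,\dots,\zeta^{Q^{h-1}}\}$, the set $B$ determines subsets $B_0,\dots,B_{h-1}$ of $\{1,\dots,n_\theta\}$ of size $n'_\theta$, and the factor is
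\[
\prod_{g\in\ZZ/h}\ \frac{\prod_{j\in B_g,\,k\notin B_{g+1}}(Qu_{g,j}-u_{g+1,k})}{\prod_{j\in B_g,\,k\notin B_g}(u_{g,j}-u_{g,k})}.
\]
Choose $u_{g,j}=Q^gu_j$ for $0\leqslant g<h$, with the $u_j$ distinct. The factor vanishes unless all the $B_g$ are equal, and then it is $\prod_{j\in B_0,k\notin B_0}(Q^hu_j-u_k)/(u_j-u_k)$. The sum over $B_0$ is the required binomial coefficient \cite[III.1]{Mac}.
\end{proof}

Let $c_n\in J_n$ be the function $\prod_j(\xi_j-1)$. Raising the variables to the powers $t$ and $Q$ gives
\begin{equation}\label{weight}
c_n\circ\tau\equiv t^nc_n,\qquad(Q^n-1)c_n\equiv0\pmod{J_n^2}.
\end{equation}

\begin{prop}\label{generators}
The two-sided ideal $I$ is generated by the functions $c_n$, placed on the parts equal to $n$ of the compositions of $m$, where $n$ runs over the integers $e\ell^j\leqslant m$ with $j\geqslant0$. In particular $I=0$ if $e>m$.
\end{prop}

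\begin{proof}
We show by induction on $n$ that $J_n$, placed on any part, lies in the ideal generated by these elements. If $n=1<e$, then $J_1=0$.

Suppose that $n>1$ is not of the form $e\ell^j$. By the $q$-Lucas theorem, some $\binom{n}{i}_Q$ with $0<i<n$ is prime to $\ell$. By \eqref{digon}, $\x\y$ is then a unit of the local ring $A_n$. Any $f\in J_n$ equals $(\x\y)^{-1}\x f^+\y$, with $f^+\in J_{(i,n-i)}$, and the inductive hypothesis applies.

Now let $n=e\ell^j$. Apply Lemma~\ref{shuffle} to $f=c_i\otimes1$, and expand in the variables $\bar\xi_k=\xi_k-1$. The term of lowest degree is
\[
\sum_{|B|=i}\ \prod_{k\in B}\bar\xi_k\prod_{k\in B,\ k'\notin B}\frac{Q\bar\xi_k-\bar\xi_{k'}}{\bar\xi_k-\bar\xi_{k'}},
\]
which is $Q^{i(n-i)}$ times the $i$th elementary symmetric function of the $\bar\xi_k$ \cite[III.2]{Mac}. So the elements $\x(c_i\otimes1)\gamma\y$, for $0<i<n$, together with $c_n$, span $J_n/J_n^2$. They generate $J_n$ by Nakayama's lemma, and the inductive hypothesis applies again.
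\end{proof}

\begin{prop}\label{functional}
If $e\leqslant m$, there is a surjective $\Zl$-linear map $\varphi:I/I^2\to\Zl/\ell^a$ such that $\varphi\circ\vartheta=t^e\varphi$.
\end{prop}

\begin{proof}
For $n<e$ we have $A_n=\Zl$. The nontrivial labels in $X_e$ are the orbits of the nontrivial $\ell^a$th roots of unity. The preceding proof shows that $J_e=c_eA_e$, so $A_e=\Zl[c_e]$ by Nakayama's lemma. The minimal polynomial of $c_e$ is $\prod_{s\in X_e}(Y-c_e(s))$. Therefore $J_e/J_e^2$ is cyclic, with annihilator generated by
\[
\prod_{\zeta^{\ell^a}=1,\ \zeta\neq1}(\zeta-1)=\pm\ell^a,
\]
and $\tau$ acts on it by $t^e$.

Let $\lambda=(e,1,\dots,1)$, completed by zeros. Given an element of $I$, take its coefficient at the diagonal matrix $\mathrm{diag}(\lambda)$. This lies in $J_\lambda$. Evaluate it at the label $\{1\}$ on all parts but the first, and reduce modulo $J_e^2$. This defines a surjection $\varphi:I\to J_e/J_e^2$ with $\varphi(zhz^{-1})=t^e\varphi(h)$.

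It remains to show that $\varphi$ kills $[M,f][M',f']$ for $f\in J_M$ and $f'\in J_{M'}$. We may assume that $M$ has row sums $\lambda$ and that $J_M\neq0$. Then $M$ has an entry at least $e$, so each of its rows has at most one nonzero entry. Hence $[M,f]\in J_\lambda\Bb$. Symmetrically we may assume $[M',f']\in\Bb J_\lambda$. The diagonal coefficient of the product then lies in $J_\lambda^2$.
\end{proof}

\section{Classification of the simple blocks}\label{S7}

Let $\Bb'=\Bb(m',Q',t')$, and use primes for the objects attached to it. Recall that a Morita equivalence matches two-sided ideals, their products, the corresponding bimodules, and the centres of the quotient algebras.

\subsection{}
We begin in characteristic $\ell$.

\begin{prop}\label{modl}
Suppose that $\Bb_{\Fl}$ and $\Bb'_{\Fl}$ are Morita equivalent. Then $m=m'$. If $e\leqslant m$, then $e'\leqslant m$ and $t'^{\,e'}\equiv t^{\pm e}\bmod\ell$.
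\end{prop}

\begin{proof}
By Lemma~\ref{radical}, the equivalence matches $I_{\Fl}$ with $I'_{\Fl}$. The centres of the quotients have dimensions $m$ and $m'$, so $m=m'$. The element $z$ corresponds to a scalar multiple of $z'^{\pm1}$, so $\vartheta$ corresponds to $\vartheta'^{\pm1}$. By Propositions~\ref{generators} and~\ref{functional}, $(I/I^2)_{\Fl}$ is nonzero exactly when $e\leqslant m$. By \eqref{weight}, $\vartheta$ acts on its generators by the scalars $t^{e\ell^j}$, which are all congruent to $t^e$ modulo $\ell$. Hence $\vartheta$ is the scalar $t^e$.
\end{proof}

\subsection{}
The next lemma recovers $Q$. The geometry of the centre is used in a similar way in \cite{ABPS}, for $\mathrm{SL}_3$.

\begin{lemm}\label{parameter}
If $m\geqslant3$ and $H_m(Q^{-1})$, $H_m(Q'^{-1})$ are Morita equivalent over $\Ql$, then $Q=Q'$.
\end{lemm}

\begin{proof}
The spectrum $Y$ of the centre is the variety of multisets of $m$ nonzero scalars. A \emph{segment} is a set $\{u,uQ,\dots,uQ^{k-1}\}$. The number $n(y)$ of simple modules above $y\in Y$ is the number of ways of writing $y$ as an unordered sum of segments \cite{Ro}. The equivalence gives an isomorphism $Y\to Y'$ preserving this function.

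Cut $y$ into maximal pieces whose underlying sets are segments; $n$ is multiplicative over the pieces. For a piece of size $k$, list the segments of a decomposition by increasing initial point, and then by length. The resulting sequence of lengths determines the decomposition. So the piece has at most $2^{k-1}$ decompositions, with equality exactly when it is itself a segment.

It follows that the locus $n=2^{m-1}$ is the curve $Z$ of segments of length $m$. It also follows that the two-dimensional components of the closure of the locus $n\geqslant2^{m-2}$ are the surfaces $Z_{ij}$ of sums of two segments of lengths $i\geqslant j\geqslant1$, where $i+j=m$. For $i>j$, the normalization of $Z_{ij}$ is a two-dimensional torus, with coordinates the initial points $u,u'$ of the two segments. For $i=j$ it is the symmetric square of $\mathbf G_{\rm m}$, which is not a torus.

Since $m\geqslant3$, the surface $Z_{m-1,1}$ is thus mapped to some $Z'_{ij}$ with $i>j$. In the normalization of $Z_{ij}$, the preimage of $Z$ consists of the two cosets $u'/u=Q^i$ and $u'/u=Q^{-j}$, whose ratio is $Q^m$. An isomorphism of varieties between tori is a translate of a group isomorphism, so it preserves this ratio up to inversion. Hence $Q^m=Q'^{\pm m}$, and $Q=Q'$.
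\end{proof}

\subsection{}
We now assume that $\ell$ is odd, and prove Theorem~B.

\begin{proof}[Necessity of the conditions]
Suppose that $\Bb$ and $\Bb'$ are Morita equivalent. Then $m=m'$ by Proposition~\ref{modl}. The summands of \eqref{generic} are the blocks over $\Ql$. So $I$ corresponds to the kernel $I''$ of the projection of $\Bb'$ onto the summand of some type $(r_\theta)$.

By Lemma~\ref{radical}, $I''$ and $I'$ have the same image in $\Bb'_{\Fl}$. Both are direct sums of saturated submodules of the $A'_M$, so they have the same corank in each $A'_M$. Taking for $M$ the identity matrix, we see that exactly one sequence of $m$ colours of cardinality one has type $(r_\theta)$. The type is unchanged by permuting the sequence or by applying $\tau'$ to one term. So the sequence is constant, equal to a root of unity $\zeta$ fixed by $Q'$ and $t'$. Multiplying all labels by $\zeta^{-1}$ is an automorphism of $\Bb'$. Composing with it, we may assume that $I''=I'$.

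Now $z$ corresponds to $cz'^{\pm1}$, where $c\in\Zl^\times$ because both elements are units of a free $\Zl$-algebra. So $(I/I^2,\vartheta)$ corresponds to $(I'/I'^2,\vartheta'^{\pm1})$. Replacing $t'$ by its inverse, we may take the sign to be $+$.

Over $\Ql$, the algebra $\Bb/I$ is Morita equivalent to $H_m(Q^{-1})$, so (ii) follows from Lemma~\ref{parameter}. Also $I=0$ if and only if $e>m$, so we may assume that $e,e'\leqslant m$.

We claim that $e=e'$ and $a=a'$. For $m\geqslant3$ this follows from (ii). For $m\leqslant2$, the only integer $n$ occurring in Proposition~\ref{generators} is $e$. By \eqref{weight} and Proposition~\ref{functional}, the annihilator of $I/I^2$ is then $\ell^a\Zl$, so $a=a'$. If $m=1$, then $e=e'=1$. If $m=2$, then $e=1$ exactly when more than one summand of \eqref{generic} has a two-dimensional centre. This proves the claim.

By Proposition~\ref{functional} for $\Bb'$, the quotient of $I/I^2$ by $\vartheta-t'^{\,e}$ and $\ell^a$ is a faithful $\Zl/\ell^a$-module. As a bimodule it is generated by the finitely many elements of Proposition~\ref{generators}. The ideals of $\Zl$ are totally ordered, so one of these generators has annihilator exactly $\ell^a\Zl$. By \eqref{weight}, it is killed by $t'^{\,e}-t^{e\ell^j}$ for some $j$. Together with the symmetric statement, this gives
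\[
t'^{\,e}\equiv(t^e)^{\ell^j},\qquad t^e\equiv(t'^{\,e})^{\ell^{j'}}\pmod{\ell^a}.
\]
Write $(\ZZ/\ell^a)^\times$ as the product of a group of order $\ell-1$ and an $\ell$-group. The first components of $t^e$ and $t'^{\,e}$ agree. The second components have the same order, so either $j=0$ or both are trivial. Hence $t'^{\,e}\equiv t^e\bmod\ell^a$.
\end{proof}

\begin{proof}[Sufficiency of the conditions]
The closure of $Q^\ZZ$ in $\ZZ_\ell^\times$ is the subgroup $\{u:u^e\equiv1\bmod\ell^a\}$, and it acts trivially on labels. Replace $t'$ by its inverse if necessary. Then (iii) implies that $\Bb$ and $\Bb'$ have the same labels of cardinality at most $m$, the same rings $A_n$, and the same $\tau$. If $m\geqslant3$, the parameters $v_\theta$ also agree. If $m=1$, they do not occur in \eqref{product}. In both cases $\Bb=\Bb'$.

Let $m=2$. Put $v=Q^{-1}$, $v'=Q'^{-1}$ and $u=(1+v')/(1+v)$. By (iii), $u$ is a unit, and $u\equiv1\bmod\ell^a$ if $e=1$. The rule
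\[
T_\pi\mapsto T_\pi,\qquad1+T_{\sigma_1}\mapsto u(1+T_{\sigma_1})
\]
defines an isomorphism $H_2(v')\to H_2(v)$, which preserves the idempotents $\Sigma_\lambda/P_\lambda$. Over $\Ql$, the map $M\mapsto T_M/P_\mu$ identifies $S(n,2;v)$ with the matrix algebra $\bigoplus\Sigma_\lambda H_2(v)\Sigma_\mu$. The factors of \eqref{generic} with $r_\theta\leqslant1$ do not involve the parameter. We therefore obtain an isomorphism $\Bb'_{\Ql}\to\Bb_{\Ql}$.

This isomorphism fixes the rings $A_\lambda$, the rotations, the identifications between $(2,0)$ and $(0,2)$, and the split $\y$. It sends the merge $\x$ to $\x f$, where $f$ takes the value $u$ on pairs of equal colours and $1$ on other pairs. These elements generate the two lattices, since by Lemma~\ref{symm} the element $C_d$ of the transposition is $\y\x-\eps_{(1,1)}$. It remains to check that $f\in A_{(1,1)}^\times$. If $e>1$, then $f=u$. If $e=1$, then
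\[
f=1+\frac{u-1}{\ell^a}\sum_{i=0}^{\ell^a-1}(\xi_1/\xi_2)^i,
\]
which lies in $A_{(1,1)}$ and takes unit values.
\end{proof}

\subsection{}
We end with an example. Let $F=\mathbf Q_2$ and $\ell=31$, and let $D,D'$ be central division algebras of degree $5$ whose uniformizers act on the residue field $\mathbf F_{32}$ with $t=2$ and $t'=4$. Here $e=a=1$.

By \eqref{generic}, for every $m$ the principal $\ell$-blocks of $\GL_m(D)$ and $\GL_m(D')$ become equivalent over $\Ql$. By Proposition~\ref{modl} they are inequivalent over $\Fl$, since $4\not\equiv2^{\pm1}\bmod31$. Neither is equivalent to a simple block of a split general linear group, since for such a block $t$ is a power of $Q$ and so $t^e\equiv1\bmod\ell$.

\begin{rema}\label{cancel}
For $m=1$, these two blocks are the group algebras of $\ZZ/31\rtimes_2\ZZ$ and $\ZZ/31\rtimes_4\ZZ$. The two groups become isomorphic after taking the product with $\ZZ$, because $\GL_2(\ZZ)$ acts transitively on the surjections $\ZZ^2\to\ZZ/5$. As $\Bb(1,2,1)=\Zl[\ZZ]$, we get
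\[
\Bb(1,32,2)\otimes\Bb(1,2,1)\simeq\Bb(1,32,4)\otimes\Bb(1,2,1).
\]
So the Morita classes of the tensor factors in Theorem~A are not, in general, determined by the block.
\end{rema}

\end{document}
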